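\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Constructing and sampling $t$-wise uniform permutations\\ via local central limit theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm which, for all $t\le n$, constructs an exactly $t$-wise uniform set of $n^{O(t)}$ permutations of $n$ points in time $n^{O(t)}$. This size is optimal up to the constant in the exponent. Kuperberg, Lovett, and Peled proved that such sets exist and left open the problem of finding them efficiently. We also give a polynomial-time algorithm which samples almost uniformly from all $t$-wise uniform sets of size $N$, for every admissible $N$ between $n^{Ct^2}$ and $(n!)^{1/3}$.

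The existence proof applies a local central limit theorem to an event of exponentially small probability. Our sampler makes it algorithmic by extending a method of Jain, Perkins, Sah, and Sawhney from one linear constraint to $n^{\Theta(t)}$ constraints. The main new ingredient is a recursive construction of random-looking permutations whose $t$-point statistics can be adjusted exactly after they have been drawn.
\end{abstract}

\maketitle

\section{Introduction}

Small sample spaces with limited independence are a basic tool in derandomization, hashing, and design theory. For functions on a finite field, polynomials of degree less than $t$ give exact $t$-wise independence with optimal size. The analogous problem for permutations has proved much harder. A nonempty set $\mathcal F\subseteq S_n$ is \emph{$t$-wise uniform} if a random member of $\mathcal F$ sends each $t$-tuple of distinct points to a uniformly random such tuple. Its size must be a multiple of
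\[q=n(n-1)\cdots(n-t+1)\ge n^{t/2}.\]
Affine and projective groups give optimal examples for $t=2,3$ and suitable $n$. For $t\ge4$ and $n\ge25$, however, the only $t$-transitive groups are $A_n$ and $S_n$ (see \cite{Cam}).

Kuperberg, Lovett, and Peled \cite{KLP} proved that $t$-wise uniform sets of size $n^{O(t)}$ always exist. Their argument gives no efficient way to find one, and they posed the problem of making it algorithmic. To our knowledge, the smallest constructions for fixed $t\ge4$ and infinitely many $n$ are those of Finucane, Peled, and Yaari \cite{FPY}, with the exponential bound $t^{2n}$.

Efficient constructions are known for several relaxations. Kassabov \cite{Kas} and Kaplan, Naor, and Reingold \cite{KNR} obtain approximate uniformity. Alon and Lovett \cite{AL} obtain exact uniformity by placing unequal weights on $n^{O(t)}$ permutations. Harvey and Sahami treat orthogonal arrays \cite{HS1}, and also families in which only the relative order of $t$ images must be uniform \cite{HS2}. Our first result solves the original problem for permutations.

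\begin{theorem}\label{thm:construct}
There are an absolute constant $C$ and a deterministic algorithm with the following property. Given $n\ge2$, $1\le t\le n$, and a multiple $N$ of $q$ with $n^{Ct}\le N\le n!/n^{Ct}$, the algorithm lists a $t$-wise uniform set of exactly $N$ permutations in time $N^{O(1)}$.

In particular, for all $1\le t\le n$, a $t$-wise uniform set of size $n^{O(t)}$ can be constructed in deterministic time $n^{O(t)}$.
\end{theorem}

The running time is polynomial in the size of the output. We do not claim that a single member can be evaluated in time polynomial in $t\log n$.

The sets in Theorem \ref{thm:construct} are far from typical, since they contain many pairs of permutations that agree on almost all points. It is natural to ask for a \emph{random} $t$-wise uniform set instead. Rejection sampling takes exponential time, and we know of no earlier efficient sampler, even for $t=2$. Our second result provides one.

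\begin{theorem}\label{thm:sample}
There are an absolute constant $C$ and a randomized algorithm with the following property. Given $n\ge2$, $1\le t\le n$, and a multiple $N$ of $q$ with $n^{Ct^2}\le N\le(n!)^{1/3}$, the algorithm lists a $t$-wise uniform set of $N$ permutations in expected time $N^{O(1)}$. The law of the output is within total variation distance $N^{-1/C}$ of the uniform law on all such sets.
\end{theorem}

We do not know whether $n^{Ct^2}$ can be lowered to $n^{Ct}$ here.

\subsection{Local central limit theorems}
Our sampler draws on the work of Jain, Perkins, Sah, and Sawhney \cite{JPSS}, who used a local central limit theorem (LCLT) to impose an exact constraint algorithmically. To sample an independent set of a prescribed size, they first tune a fugacity so that the mean size is about right. They then sample everything except a collection of conditionally independent two-state sites, which come from the method of Dobrushin and Tirozzi \cite{DT}. Finally, they set those sites so as to reach the exact size. The LCLT and its proof control the bias and the cost of this procedure.

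Our sampler follows the same plan, and our deterministic construction resembles it. Being $t$-wise uniform means that a sum of $N$ vectors, in dimension $d=n^{\Theta(t)}$, equals its mean. There are three new difficulties.

First, one choice of fugacity leaves an error of order $\sqrt N$, and in high dimension we cannot afford to reject until the error is small. We therefore retune the fugacity after each permutation, as in work on conditioned random walks \cite{BC}. The deterministic counterpart is a greedy rule in the style of herding \cite{CWS}.

Second, we must express the remaining error as a short sum of available moves. This resembles a closest vector problem. We solve it by showing that the linear relations among permutations of small support are spanned by short relations of an explicit form. The moves are set aside in advance, as in the absorbing method \cite{RRS,Kee}. These two steps prove Theorem \ref{thm:construct}.

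Third, a random list of permutations does not visibly contain such moves. We plant them, in the spirit of Ajtai's generation of a random lattice together with a short basis \cite{Ajt}. The effect of a fixed transposition on $t$-point statistics depends only on the $(t-1)$-point statistics of the other points, so we can build the moves by induction on $t$. They retain enough randomness to be hidden among independent permutations. The LCLT then shows that they remain hidden after conditioning on exact uniformity, although this event is exponentially unlikely.

\subsection{Additional results}
A \emph{$t$-design} is a nonempty list of $k$-subsets of $[n]$, called blocks, in which all $t$-subsets are covered equally often. It is \emph{simple} if no block is repeated. Small simple designs exist for all parameters \cite{KLP}. We obtain constructions in which $k$ may grow arbitrarily with $n$.

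\begin{corollary}\label{cor:design}
Let $1\le t\le k\le n$. A $t$-design on $[n]$ with $n^{O(t)}$ blocks of size $k$ can be constructed in deterministic time $n^{O(t)}$. A simple one with $n^{O(t^2)}$ blocks can be constructed in expected time $n^{O(t^2)}$.
\end{corollary}

\subsection{Outline}
Section \ref{sec:prelim} collects known facts about the lattice of $t$-point statistics. Section \ref{sec:lclt} proves the form of the LCLT that we need. Theorem \ref{thm:construct} is proved in Section \ref{sec:det}. Theorem \ref{thm:sample} and Corollary \ref{cor:design} are proved in Section \ref{sec:rand}.

\subsection{Notation}
Permutations compose from right to left, and $1$ is the identity. Let $\varphi(g)$ be the $q\times q$ permutation matrix by which $g\in S_n$ acts on $t$-tuples of distinct points. We extend $\varphi$ linearly to the group ring, so every row of $\varphi(c)$ sums to the sum of the coefficients of $c$.

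Unless stated otherwise, $\E$ refers to a uniform $g\in S_n$. Put $\mu=\E\varphi(g)$ and $\xi(g)=\varphi(g)-\mu$. For a tuple $X$ of permutations, write $\varphi(X)=\sum_i\varphi(X_i)$ and $\xi(X)=\sum_i\xi(X_i)$. Thus $X$ is $t$-wise uniform exactly when $\xi(X)=0$.

All implicit constants are absolute and do not depend on $C$, which is chosen last.

\section{Preliminaries}\label{sec:prelim}

We assume throughout that $n\ge2t+2$. For large $C$, this follows from the bounds on $N$ in either theorem.

Let $H$ be the real span of the matrices $\xi(g)$, and let $d=\dim H\le q^2\le n^{2t}$. The differences $\varphi(g)-\varphi(g')$ generate a lattice $\Lambda$ of full rank in $H$. We give $H$ the inner product for which $\xi$ has identity covariance. This inner product is rational and computable in time $n^{O(t)}$, since it is given by the pseudoinverse of an explicit covariance matrix. Norms, volumes, $\det\Lambda$, and the dual lattice $\Lambda^*$ all refer to it. For $z\in H$ and $g\in S_n$,
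\begin{equation}\label{eq:iso}
\E\ip z\xi^2=\|z\|^2,\qquad \E[\ip z\xi\,\xi]=z,\qquad\|\xi(g)\|^2=d.
\end{equation}
For the last identity, note that left multiplication by $\varphi(g)$ preserves the law of $\xi$ and hence the norm. So all the $\xi(g)$ have the same norm, and $\E\|\xi\|^2=d$.

Let $V$ be the span of the entries of $\varphi$, viewed as functions on $S_n$. Its members are the functions $\ip\theta\xi+a$ with $\theta\in H$ and $a\in\R$. We extend functions on $S_n$ linearly to the group ring.

\begin{definition}
For a set $T$ of $j$ disjoint transpositions, put $e_T=\prod_{\tau\in T}(1-\tau)$. A \emph{pod of order $j$} is an element $ge_T\in\Z[S_n]$ with $g\in S_n$.
\end{definition}

The name comes from the corresponding objects for designs \cite{GJ}. A pod of order $j\ge1$ has $2^{j-1}$ coefficients equal to $1$ and equally many equal to $-1$. Its negative is again a pod.

The next two lemmas are essentially contained in \cite{KLP}. We use two standard facts (see \cite{Sag}). By Young's rule, the irreducible module $S^\lambda$ has a nonzero vector fixed by the Young subgroup $S_\nu$ if and only if $\lambda\trianglerighteq\nu$. By the Robinson--Schensted correspondence, exactly $\sum_{\lambda_1\ge\ell}(\dim S^\lambda)^2$ permutations have an increasing subsequence of length $\ell$.

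\begin{lemma}\label{lem:kernel}
The pods of order $t+1$ span $\ker\varphi\subseteq\R[S_n]$. Equivalently, a function lies in $V$ if and only if it vanishes on all of them. This also holds for $t=0$, where $\varphi(g)=1$.
\end{lemma}

\begin{proof}
These pods span the two-sided ideal generated by any one $e_T$ with $|T|=t+1$. This ideal is the sum of the matrix blocks $\lambda$ of $\R[S_n]$ on which $e_T$ is nonzero. Now $e_T$ is a multiple of the projection onto the sign character of $S_\nu$, where $\nu=(2^{t+1},1^{n-2t-2})$. Writing primes for conjugate partitions, it is therefore nonzero on $S^\lambda$ exactly when $\lambda'\trianglerighteq\nu$. This says that $\lambda\trianglelefteq(n-t-1,t+1)$, or $\lambda_1<n-t$.

On the other hand, $S^\lambda$ occurs in $\varphi$ exactly when $\lambda\trianglerighteq(n-t,1^t)$, that is, when $\lambda_1\ge n-t$. So $\ker\varphi$ consists of the same blocks.
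\end{proof}

\begin{lemma}\label{lem:div}
If $q\mid N$, then $\xi(X)\in\Lambda$ for every $X\in S_n^N$.
\end{lemma}

\begin{proof}
Let $G$ be the set of permutations with an increasing subsequence of length $n-t$. The previous proof and the Robinson--Schensted correspondence give $|G|=\dim V$. For $g\in G$, fix such a subsequence. Let $f_g\in V$ be the indicator of agreeing with $g$ in the other $t$ positions.

The lexicographically first permutation in the support of $f_g$ is $g$. Hence the matrix $(f_g(g'))_{g,g'\in G}$ is unitriangular, and every integer-valued $f\in V$ is an integer combination of the $f_g$. Since $\E f_g=1/q$, we get $q\E f\in\Z$ for every such $f$. By lattice duality, $q\mu\in\varphi(\Z[S_n])$. Thus $\xi(X)=\varphi(c)$ for some $c\in\Z[S_n]$. Taking row sums shows that the coefficients of $c$ sum to zero.
\end{proof}

\section{Proof of the local central limit theorem}\label{sec:lclt}

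For a uniform $X\in S_n^N$, let $p_N(x)=\PP[\xi(X)=x]$. The following is a version for independent samples of the LCLT in \cite{KLP}, and its proof follows theirs.

\begin{theorem}\label{thm:lclt}
There is an absolute constant $C_0$ such that for all $N\ge n^{C_0t}$ and $x\in N\xi(1)+\Lambda$,
\[\left|\frac{(2\pi N)^{d/2}}{\det\Lambda}\,p_N(x)-e^{-\|x\|^2/(2N)}\right|\le N^{-1/10}.\]
\end{theorem}

Let $\psi(\theta)=\E e^{i\ip\theta\xi}$, and let $D$ be the Voronoi cell of $2\pi\Lambda^*$ at the origin. We start with the low frequencies. By \eqref{eq:iso}, $\E|\ip\theta\xi|^3\le\sqrt d\|\theta\|^3$. So there is an absolute $c_0\in(0,1)$ such that
\begin{equation}\label{eq:low}
\log\psi(\theta)=-\tfrac12\|\theta\|^2+O(\sqrt d\|\theta\|^3)\quad\text{and}\quad|\psi(\theta)|\le e^{-\|\theta\|^2/4}\qquad\text{for }\|\theta\|\le c_0/\sqrt d.
\end{equation}
The lattice $\Lambda$ is generated by vectors of norm at most $2\sqrt d$, so nonzero vectors of $2\pi\Lambda^*$ have norm at least $\pi/\sqrt d$. In particular, $D$ contains the ball in \eqref{eq:low}. The next lemma handles the rest of $D$.

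\begin{lemma}\label{lem:high}
There is $\eta\ge n^{-O(t)}$ such that $|\psi(\theta)|\le1-\eta^2$ for all $\theta\in D$ with $\|\theta\|>c_0/\sqrt d$.
\end{lemma}

\begin{proof}
Let $k=16q^4$ and draw independent uniform $g_1,\dots,g_k$. Call $j$ \emph{new} if $\varphi(g_j)$ is not a $\{0,\pm1\}$-combination of its predecessors. If there are $a$ new indices, their matrices have $2^a$ distinct subset sums. Hence $2^a\le(a+1)^{q^2}$, which gives $a\le4q^4=k/4$. Some fixed index $j$ is therefore new with probability at most $1/4$.

Fix $g\in S_n$ and multiply all the samples on the left by $gg_j^{-1}$. We see that, with probability at least $3/4$, the matrix $\varphi(g)$ is a $\{0,\pm1\}$-combination of the matrices of $j-1$ independent uniform permutations.

Set $\eta=c_0/(6\cdot2^tk\sqrt d)$, and suppose that $\theta\in D$ has $|\psi(\theta)|>1-\eta^2$. Let $f=\ip\theta\xi-\arg\psi(\theta)\in V$. Let $\tilde f$ be its reduction modulo $2\pi$ to $(-\pi,\pi]$. Then $\E(1-\cos\tilde f)\le\eta^2$, so $\E|\tilde f|\le3\eta$. By Markov's inequality, the sum of $|\tilde f|$ over the $j-1$ samples is at most $6k\eta$ with probability at least $1/2$. This event meets the event in the previous paragraph. Since $f$ is a linear function of $\varphi$, we conclude that
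\[|\tilde f(g)|\le6k\eta=c_02^{-t}/\sqrt d\qquad\text{for every }g\in S_n.\]

On a pod of order $t+1$, the value of $\tilde f$ is thus a multiple of $2\pi$ of absolute value at most $2$. It is therefore zero. By Lemma \ref{lem:kernel}, $\tilde f=\ip{\theta'}\xi+a'$ for some $\theta'\in H$ and $a'\in\R$. Taking variances gives $\|\theta'\|\le c_0/\sqrt d$. Also $\theta-\theta'\in2\pi\Lambda^*$. As $\theta\in D$, it follows that $\|\theta\|\le\|\theta'\|\le c_0/\sqrt d$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{thm:lclt}]
Each $\xi(g)$ has Frobenius norm at most $\sqrt q$. By \eqref{eq:iso}, each $z\in H$ then has Frobenius norm at most $\sqrt q\|z\|$. A lattice of integer matrices has covolume at least $1$ in the Frobenius norm, so $\det\Lambda\ge q^{-d/2}$. Fourier inversion gives
\[\frac{(2\pi N)^{d/2}}{\det\Lambda}\,p_N(x)=\Big(\frac N{2\pi}\Big)^{d/2}\int_D\psi(\theta)^Ne^{-i\ip\theta x}\,d\theta.\]
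The volume of $D$ is $(2\pi)^d/\det\Lambda$. By Lemma \ref{lem:high}, the region $\|\theta\|>c_0/\sqrt d$ contributes at most $(2\pi Nq)^{d/2}e^{-\eta^2N}$.

On the remaining ball, substitute $u=\sqrt N\theta$ and compare with
\[e^{-\|x\|^2/(2N)}=(2\pi)^{-d/2}\int_He^{-\|u\|^2/2}e^{-i\ip ux/\sqrt N}\,du.\]
For $\|u\|\le N^{1/10}$, the integrands agree up to a factor $1+O(\sqrt dN^{-1/5})$ by \eqref{eq:low}. For larger $u$, both are bounded by $e^{-\|u\|^2/4}$. The total error is at most
\[O(\sqrt dN^{-1/5})+2^{d+1}e^{-N^{1/5}/8}+(2\pi Nq)^{d/2}e^{-\eta^2N},\]
which is at most $N^{-1/10}$ when $C_0$ is large.
\end{proof}

\section{Deterministic algorithms}\label{sec:det}

\subsection{Short representations of lattice vectors}
Let $B_m$ be the set of permutations that move at most $m$ points, and put $r=12(t+1)$. Then $|B_r|=n^{O(t)}$. We first show that Lemma \ref{lem:kernel} remains true inside this small set.

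\begin{lemma}\label{lem:local}
The pods of order $t+1$ supported in $B_r$ span $\ker\varphi\cap\R^{B_r}$.
\end{lemma}

\begin{proof}
All pods in this proof have order $t+1$. Call a function on $B_m$ \emph{consistent} if it vanishes on all pods supported in $B_m$. By Lemma \ref{lem:kernel} and duality, it suffices to extend each consistent function on $B_r$ to a consistent function on $S_n$. So let $m>r$ and let $f$ be consistent on $B_{m-1}$. We extend it to $B_m$.

A \emph{shortening system} for $g$ is a set $T$ of $t+1$ disjoint transpositions, each of the form $(a\ g(a))$ with $g(a)\ne a$. If $\rho$ is the product of a nonempty subset of $T$, then $g\rho$ moves fewer points than $g$. If $g$ moves $m$ points, it has a shortening system avoiding any given $4(t+1)$ points. Indeed, in a greedy choice there are always fewer than $6(t+1)$ points to avoid, and each excludes at most two values of $a$.

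For each $g$ moving exactly $m$ points, choose a shortening system $T$ and define $f(g)$ by the equation $f(ge_T)=0$.

Now let $ge_U$ be a pod supported in $B_m$, and let $T$ be any shortening system for $g$ that shares no point with $U$. Then $T$ is a shortening system for every permutation in the support of $ge_U$. So for each $\rho$ as above, the pod $ge_U\rho=g\rho e_U$ is supported in $B_{m-1}$. Expanding $e_T$ gives
\begin{equation}\label{eq:commute}
f(ge_Ue_T)=f(ge_U).
\end{equation}

Suppose that $g$ moves $m$ points. Applying \eqref{eq:commute} twice shows that $f(ge_T)=f(ge_U)$ for shortening systems $T,U$ with no common point. For any two shortening systems there is a third avoiding both. Hence $f(ge_T)=0$ for every shortening system $T$ of $g$. The same holds for $g\in B_{m-1}$ by consistency.

Finally, let $ge_U$ be supported in $B_m$ but not in $B_{m-1}$. Up to a change of sign, we may assume that $g$ moves $m$ points. Choose a shortening system $T$ for $g$ that avoids $U$. By \eqref{eq:commute}, $f(ge_U)$ is a signed sum of the values $f(g'e_T)$ over $g'$ in the support of $ge_U$. All these values are zero.
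\end{proof}

Let $\mathcal P$ be the set of pods of order $1$ supported in $B_r$, so that $|\mathcal P|=n^{O(t)}$.

\begin{lemma}\label{lem:decode}
For $R\ge1$ there is an integer $L(R)\le n^{O(t)}R$ with the following property. Given $z\in\Lambda$ with $\|z\|\le R$, one can find in deterministic time $(n^tR)^{O(1)}$ a list of at most $L(R)$ members of $\mathcal P$ whose images under $\varphi$ sum to $z$.
\end{lemma}

\begin{proof}
Write an involution as a product of disjoint transpositions and expand:
\[\tau_1\cdots\tau_k=\sum_{I\subseteq[k]}\prod_{i\in I}(\tau_i-1).\]
The terms with $|I|>t$ lie in $\ker\varphi$. The other terms are supported in $B_{2t}$ and have total $\ell_1$-norm at most $\sum_{j\le t}\binom kj2^j\le(n+1)^t$. Every permutation $g$ is a product of at most two involutions. Hence $\varphi(g)=\varphi(c_g)$ for some $c_g\in\Z^{B_{4t}}$ with $|c_g|_1\le(n+1)^{2t}$.

It follows that $\varphi(c)=z$ has an integer solution supported in $B_r$. By \eqref{eq:iso}, it also has the real solution $\E[\ip z{\xi(g)}c_g]$, of $\ell_1$-norm at most $(n+1)^{2t}R$. Compute an integer solution $c^0$ using the Hermite normal form, which takes polynomial time \cite{KB}. Compute a real solution $c^1$ of least $\ell_1$-norm by linear programming. Both are supported in $B_r$.

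By Lemma \ref{lem:local}, we can find a basis $P_1,P_2,\dots$ of $\ker\varphi\cap\R^{B_r}$ among the $n^{O(t)}$ pods of order $t+1$ supported in $B_r$. Write $c^0-c^1=\sum_ja_jP_j$ and round as in \cite{Bab}:
\[c=c^0-\sum_j\lfloor a_j\rfloor P_j=c^1+\sum_j(a_j-\lfloor a_j\rfloor)P_j.\]
Then $c$ is an integer solution with $|c|_1\le(n+1)^{2t}R+2^{t+1}|B_r|$.

The coefficients of $c$ sum to zero, so $c$ is a sum of $|c|_1$ terms $\pm(g-1)$ with $g\in B_r$. Factor each such $g$ into at most $r$ transpositions of the points it moves. Then $\pm(g-1)$ telescopes into at most $r$ members of $\mathcal P$.
\end{proof}

\subsection{Steering the sum}
Call $g$ \emph{good} for $z\in H$ if $\ip z{\xi(g)}\ge\|z\|/(4\sqrt d)$. Put $R_0=5d^{3/2}$.

\begin{lemma}\label{lem:steer}
Let $z\in H$ be rational.
\begin{enumerate}
\item At least $n!/(4d)$ permutations are good for $z$.
\item Given a list $F$ of at most $n!/(4d)$ permutations, a good $g\notin F$ can be found deterministically, in time polynomial in $n^t$, $|F|$, and the bit length of $z$.
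\item Suppose that $z_{k+1}=z_k-\xi(g_k)$, where $g_k$ is good for $z_k$. Then $\|z_k\|\le R_0$ for all $k\ge8\sqrt d\|z_0\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two parts are immediate for $z=0$. Otherwise let $f=\ip z\xi/\|z\|$ and $w=f(f+\sqrt d)$. By \eqref{eq:iso}, we have $|f|\le\sqrt d$, $w\le2d$, and $\E w=1$. If $w(g)\ge1/2$, then $g$ is good. Since $1\le1/2+2d\,\PP[w\ge1/2]$, part (1) follows.

For (2), the function $w-2d\mathbf 1_F$ has mean at least $1/2$. Fix $g(1),g(2),\dots$ in turn without decreasing its conditional mean. The resulting $g$ is good and lies outside $F$. The conditional means can be computed because $w$ is a combination of $n^{O(t)}$ indicators, each prescribing at most $2t$ values of $g$. They involve only one square root, so they can be compared exactly.

For (3), we have $\|z_{k+1}\|^2\le\|z_k\|^2-\|z_k\|/(2\sqrt d)+d$. If $\|z_k\|\ge4d^{3/2}$, the norm therefore drops by at least $1/(8\sqrt d)$. Otherwise $\|z_{k+1}\|\le4d^{3/2}+\sqrt d\le R_0$.
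\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thm:construct}]
The \emph{type} of a pod written as $ge_T$ consists of $T$ and the restriction of $g$ to the points of $T$. There are at most $n^{4j}$ types of order $j$. Each contains $(n-2j)!$ pods, and these have pairwise disjoint supports.

Let $L=L(R_0)$. For every type of order $1,\dots,t$, reserve $Ln^t$ pods of that type, with all reserved supports disjoint. Their union has size $m=n^{O(t)}$. A greedy choice succeeds, since $(n-2t)!\ge n!/n^{2t}>m$ for large $C$.

Start with the $m/2$ permutations that have coefficient $-1$ in a reserved pod. Let $z$ denote minus the sum of $\xi$ over the current set. Initially $\|z\|\le m\sqrt d$. Add permutations one at a time until there are $N$, each good for the current $z$ and distinct from all reserved or previously added permutations. Lemma \ref{lem:steer}(2) applies because $N+m\le n!/(4d)$. Since $N-m/2\ge8dm$, we end with $\|z\|\le R_0$. By Lemma \ref{lem:div}, $z\in\Lambda$.

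To \emph{flip} a reserved pod $P$ is to replace its negative half by its positive half. This preserves the size of the set and adds $\varphi(P)$ to its sum. It remains to find flips whose total effect is $z$.

Lemma \ref{lem:decode} gives a list $\mathcal L_1$ of at most $L$ pods of order $1$ whose images sum to $z$. For $j=1,\dots,t$, treat each pod $ge_T$ in $\mathcal L_j$ as follows. Flip an unused reserved pod $g'e_T$ of the same type. Since $g$ and $g'$ agree on the points of $T$, we can write $g=g'\sigma_1\cdots\sigma_k$ with $k<n$ transpositions avoiding those points. Then
\[ge_T-g'e_T=\sum_{i=1}^kg'\sigma_1\cdots\sigma_i(1-\sigma_i)e_T.\]
Put the pods of order $j+1$ on the right into $\mathcal L_{j+1}$.

We have $|\mathcal L_j|\le Ln^{j-1}$, so no type is exhausted. After round $j$, the effect of all flips so far and the image of $\mathcal L_{j+1}$ sum to $z$. By Lemma \ref{lem:kernel}, the image of $\mathcal L_{t+1}$ is zero. The final set is therefore $t$-wise uniform, and every step takes time $N^{O(1)}$.

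For the last assertion, let $N$ be the least multiple of $q$ that is at least $n^{Ct}$. If $N\le n!/n^{Ct}$, use the algorithm above. Otherwise $n!\le2n^{2Ct}$, and we output $S_n$.
\end{proof}

\section{Randomized algorithms}\label{sec:rand}

\subsection{Spread reservoirs}
The reserved pods in the last proof are easy to detect. We now build replacements that can be hidden. A random tuple $Y\in S_n^m$ is \emph{$\kappa$-spread} if
\[\PP[Y_i=g_i\text{ for all }i\in I]\le(\kappa/n!)^{|I|}\]
for all $I\subseteq[m]$ and all $g_i\in S_n$. This property is preserved by concatenating independent $\kappa$-spread tuples, and by multiplying entries by fixed permutations.

\begin{definition}
A \emph{reservoir of radius $R$} is a random tuple $Y\in S_n^m$, together with a tuple $Y^z$ for each $z\in\Lambda$ with $\|z\|\le R$, such that
\[\xi(Y^z)=\xi(Y)+z.\]
We require that $Y^z_i\in\{Y_i,Y_i\tau_i\}$ for fixed transpositions $\tau_1,\dots,\tau_m$, and that the choice between the two depends only on $z$ and $i$.
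\end{definition}

\begin{lemma}\label{lem:reservoir}
Let $\kappa_t=(8n^2)^t$.
\begin{enumerate}
\item For $t\ge1$ and $R\ge1$, there is a $(\kappa_t/2)$-spread reservoir of radius $R$ and length at most $n^{O(t^2)}R$.
\item For $t\ge0$, there is a multiple $K\le n^{O(t^2)}$ of $q$ for which there are $\kappa_t$-spread tuples $X\in S_n^{K+1}$ and $X'\in S_n^K$ with $\xi(X)=\xi(1)$ and $\xi(X')=0$.
\end{enumerate}
These tuples can be sampled, and any $Y^z$ can be computed, in expected time polynomial in $n^{t^2+1}$ and, in (1), $R$.
\end{lemma}

\begin{proof}
We use induction on $t$, and write $K_t$ for the value of $K$ at level $t$. For $t=0$, take $K_0=0$ and let $X$ consist of one uniform permutation. Now let $t\ge1$, and assume (2) for the parameters $(n-2,t-1)$.

We first prove (1). Fix $P=g(1-\tau)\in\mathcal P$. Apply the induction hypothesis to the symmetric group on the $n-2$ points fixed by $\tau$, drawing $X$ and $X'$ independently. View these tuples as sums in the group ring. Then $X-X'-1$ has vanishing $(t-1)$-point statistics. By Lemma \ref{lem:kernel}, it is a combination of pods of order $t$ on those $n-2$ points. Thus $g(X-X'-1)(1-\tau)$ is a combination of pods of order $t+1$, and
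\begin{equation}\label{eq:block}
\varphi\big(g(X-X')(1-\tau)\big)=\varphi(P).
\end{equation}

Call the concatenation $(gX\tau,\,gX')$ a \emph{block} for $P$, where multiplication is entrywise. Flipping the block means multiplying all its entries on the right by $\tau$. By \eqref{eq:block}, this adds exactly $\varphi(P)$ to its sum. As a tuple in $S_n$, the block is $n^2\kappa_{t-1}$-spread, and $n^2\kappa_{t-1}\le\kappa_t/2$.

Let $Y$ consist of $L(R)$ blocks for each $P\in\mathcal P$, all independent. To form $Y^z$, apply the deterministic algorithm of Lemma \ref{lem:decode} to $z$. If $P$ occurs $a$ times in its output, flip the first $a$ blocks for $P$. This gives a reservoir of length
\begin{equation}\label{eq:length}
m=|\mathcal P|\,L(R)\,(2K_{t-1}+1).
\end{equation}

For (2), take a reservoir $Y$ of radius $R_0$ and length $m$. Let $K_t$ be the least multiple of $q$ that is at least $m+8d(m+1)$. Set $w=\xi(1)$ when constructing $X$, and $w=0$ when constructing $X'$. Start with $z=w-\xi(Y)$, so that $\|z\|\le(m+1)\sqrt d$. Until the required length is reached, append a uniformly random permutation $g$ that is good for $z$, and subtract $\xi(g)$ from $z$. At the end, $\|z\|\le R_0$ by Lemma \ref{lem:steer}(3), and $z\in\Lambda$ by Lemma \ref{lem:div}. Replacing $Y$ by $Y^z$ makes the sum of $\xi$ equal to $w$.

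By Lemma \ref{lem:steer}(1), each appended entry takes any given value with conditional probability at most $4d/n!$. Since $4d\le\kappa_t/2$, the tuple is $(\kappa_t/2)$-spread before the replacement. Prescribing the final entries on a set $I$ leaves at most $2^{|I|}$ possibilities for their earlier values. So the final tuple is $\kappa_t$-spread.

Finally, \eqref{eq:length} gives $K_t\le n^{O(t)}(K_{t-1}+1)$, whence $K_t\le n^{O(t^2)}$. Each call for (2) makes $n^{O(t)}$ recursive calls. A good permutation is found by rejection in at most $4d$ expected trials. This proves the time bounds.
\end{proof}

The next lemma hides a spread tuple among independent permutations. The calculation is that of the second moment proof of the spread lemma \cite{MNSZ}.

\begin{lemma}\label{lem:hide}
Let $Y\in S_n^m$ be $\kappa$-spread, let $\delta\in(0,1)$, and let $M\ge\kappa m^2/\delta^2$. Form $W\in S_n^M$ by placing the entries of $Y$ according to an independent uniform injection $\iota:[m]\to[M]$, and filling the other positions independently and uniformly. Then $W$ is within total variation distance $\delta$ of uniform.
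\end{lemma}

\begin{proof}
Let $\ell_\iota$ be the density of $W$ given $\iota$, relative to the uniform law. Suppose that the images of $\iota$ and $\iota'$ share $J$ positions. Integrating out all other positions shows that the uniform mean of $\ell_\iota\ell_{\iota'}$ is the mean of a product of two densities on $S_n^J$. Each is bounded by $\kappa^J$, so this mean is at most $\kappa^J$. For independent $\iota$ and $\iota'$,
\[\E\kappa^J\le\sum_{j\ge0}\kappa^j\,\E\binom Jj\le\sum_{j\ge0}\kappa^j\binom mj\Big(\frac mM\Big)^j\le e^{\delta^2}.\]
Hence the density of $W$ has variance at most $e^{\delta^2}-1\le2\delta^2$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Retuning the fugacity}
Greedy steering biases the output, so the sampler uses a gentler rule. For $v>0$ and $z\in H$, let
\[h_v(z)=v^{-d/2}e^{-\|z\|^2/(2v)}.\]

\begin{lemma}\label{lem:bridge}
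Let $0<\delta\le1/d$ be smaller than a suitable absolute constant, and let $s=\lceil\delta^{-20}\rceil$. Let $N'\ge1$ be an integer, and let $x\in H$ be rational with $\|x\|^2\le N'$. There is a randomized algorithm that fails with probability at most $\delta$, and otherwise returns $X\in S_n^{N'}$ with $\|x-\xi(X)\|\le s^{3/5}$. Each such $X$ is returned with probability at most
\[(1+O(\delta))\,(n!)^{-N'}\,\frac{h_s(x-\xi(X))}{h_{N'+s}(x)}.\]
The expected running time is polynomial in $n^t$, $N'$, $s$, and the bit length of $x$.
\end{lemma}

\begin{proof}
Put $z_{N'+s}=x$ and write $\theta_v=z_v/v$. For $v=N'+s,\dots,s+1$, draw the next permutation $g$ with probability proportional to $e^{\ip{\theta_v}{\xi(g)}}$, and set $z_{v-1}=z_v-\xi(g)$. Declare failure as soon as $\|\theta_v\|>v^{-2/5}$ for some $v\ge s$.

Before failure we have $|\ip{\theta_v}\xi|\le1$, so each draw can be made by rejection with constant acceptance probability. Taylor expansion and \eqref{eq:iso} give, for $\theta=\theta_v$,
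\begin{equation}\label{eq:tilt}
\log\E e^{\ip\theta\xi}=\tfrac12\|\theta\|^2+O(\sqrt d\|\theta\|^3),\qquad
\left\|\frac{\E[\xi e^{\ip\theta\xi}]}{\E e^{\ip\theta\xi}}-\theta\right\|=O(\sqrt d\|\theta\|^2).
\end{equation}
Since $\|\xi(g)\|^2=d$, a direct calculation gives
\[\log\frac{h_{v-1}(z_{v-1})}{h_v(z_v)}=\frac v{v-1}\Big(\ip{\theta_v}{\xi(g)}-\tfrac12\|\theta_v\|^2\Big)+O(d/v^2).\]
Thus the probability of drawing $g$ at this step is
\[\frac1{n!}\cdot\frac{h_{v-1}(z_{v-1})}{h_v(z_v)}\cdot\exp\big(O(dv^{-6/5})\big).\]
The product over $v$ telescopes, with total error $O(ds^{-1/5})=O(\delta)$ in the exponent. This proves the bound on the probability of each output.

To bound the probability of failure, note that
\[\theta_{v-1}-\theta_v=\frac{\theta_v-\xi(g)}{v-1}.\]
By \eqref{eq:tilt}, this increment is the sum of a drift of norm $O(\sqrt dv^{-9/5})$ and a martingale difference of norm at most $2\sqrt d/(v-1)$. Stop the martingale at failure.

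Suppose that failure occurs at index $v$. The initial value $\theta_{N'+s}$ has norm at most $v^{-1/2}$, and the accumulated drift has norm $O(\sqrt dv^{-4/5})$. So the martingale has norm at least $v^{-2/5}/2$. The squares of its increment bounds sum to $O(d/v)$. Azuma's inequality in each of $d$ orthonormal coordinates bounds the probability of this event by
\[2d\exp\big(-\Omega(v^{1/5}/d^2)\big)\le2d\exp\big(-\Omega(v^{1/10})\big).\]
The sum over $v\ge s$ is at most $\delta$.
\end{proof}

\subsection{The sampling algorithm}
Let $\delta=N^{-2/C}$, $s=\lceil\delta^{-20}\rceil$, and $R=s^{3/5}$. The hypotheses of Theorem \ref{thm:sample} give $d\le n^{2t^2}\le1/\delta$. They also force $n\ge3C$, so $\delta$ is as small as we wish. The algorithm is as follows.
\begin{itemize}
\item (Plant) Draw a reservoir $Y$ of radius $R$, and let $m$ be its length. Put $M=\lceil\kappa_tm^2/\delta^2\rceil$, and hide $Y$ in $W\in S_n^M$ as in Lemma \ref{lem:hide}. Write $W^z$ for the tuple obtained on replacing $Y$ by $Y^z$.
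\item (Steer) Apply Lemma \ref{lem:bridge} with $N'=N-M$ and $x=-\xi(W)$ to obtain $X$.
\item (Correct) Put $z=x-\xi(X)$ and form the concatenation $(W^z,X)$. Output the set of its entries.
\item (Fallback) If the second step fails, or two entries coincide, output instead the set given by Theorem \ref{thm:construct}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:sample}]
In the third step, $\|z\|\le R$ by Lemma \ref{lem:bridge} and $z\in\Lambda$ by Lemma \ref{lem:div}. So $W^z$ is defined and $\xi(W^z)+\xi(X)=0$. The output is therefore always $t$-wise uniform.

The numbers $s$, $m$, and $M$ are at most $\delta^{-O(1)}$, while $N=\delta^{-C/2}$. For large $C$, the expected running time is thus $N^{O(1)}$, and
\[N'\ge N/2,\qquad dM^2\le\delta N',\qquad ds\le\delta N'.\]
For every $w\in S_n^M$, the point $-\xi(w)$ has norm at most $M\sqrt d$. It lies in $N'\xi(1)+\Lambda$ by Lemma \ref{lem:div}. Theorem \ref{thm:lclt} therefore gives
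\begin{equation}\label{eq:flat}
p_{N'}(-\xi(w))=(1+O(\delta))\frac{\det\Lambda}{(2\pi N')^{d/2}}\qquad\text{for all }w\in S_n^M.
\end{equation}

We compare the algorithm with the following ideal experiment. Perform the first step, and let $\omega$ denote all its random choices. Independently draw $z\in\Lambda$ with $\|z\|\le R$ with probability $h_s(z)/\Gamma$, where $\Gamma$ is the normalizing sum. Then draw $X$ uniformly subject to $\xi(X)=-\xi(W^z)$. This is possible by \eqref{eq:flat}.

\smallskip
\emph{The algorithm is close to the ideal experiment.} The lattice $\Lambda$ contains $d$ independent vectors of norm at most $2\sqrt d$, so its Voronoi cells have radius at most $d^{3/2}$. On the cell of a point $z$ with $\|z\|\le R$, the function $h_s$ varies by a factor $\exp(O(d^{3/2}s^{-2/5}))=1+O(\delta)$. Hence
\[\Gamma\det\Lambda\le(1+O(\delta))\int_Hh_s=(1+O(\delta))(2\pi)^{d/2}.\]
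Fix $\omega$. A given $X$ determines $z=x-\xi(X)$. If $\|z\|\le R$, the ideal experiment produces $X$ with probability
\[\frac{h_s(z)}\Gamma\cdot\frac{(n!)^{-N'}}{p_{N'}(-\xi(W^z))}.\]
Also $h_{N'+s}(x)=(1+O(\delta))(N')^{-d/2}$. By Lemma \ref{lem:bridge} and \eqref{eq:flat}, the ratio of the algorithm's probability to the ideal probability is at most
\[(1+O(\delta))\frac{\Gamma\,p_{N'}(-\xi(W^z))}{h_{N'+s}(x)}\le1+O(\delta).\]
The second step fails with probability at most $\delta$. So the two laws of $(W^z,X)$ are at total variation distance $O(\delta)$.

\smallskip
\emph{The ideal experiment is close to uniform.} Let $U$ be uniform among all tuples in $S_n^N$ with $\xi(U)=0$. Its first $M$ entries equal $w$ with probability proportional to $p_{N'}(-\xi(w))$. By \eqref{eq:flat}, their law is within $O(\delta)$ of uniform on $S_n^M$.

In the ideal experiment, $z$ is independent of $\omega$, and $Y^z$ is $\kappa_t$-spread for each fixed $z$. By Lemma \ref{lem:hide}, the law of $W^z$ is within $\delta$ of uniform on $S_n^M$. Given the first $M$ entries, the remaining entries have the same conditional law in both cases. Hence the ideal tuple $(W^z,X)$ is within $O(\delta)$ of $U$.

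\smallskip
\emph{Passing from tuples to sets.} By Theorem \ref{thm:lclt}, for $i\ne j$,
\[\PP[U_i=U_j]\le\frac1{n!}\cdot\frac{\max_yp_{N-2}(y)}{p_N(0)}\le\frac2{n!}.\]
So $U$ has a repeated entry with probability at most $N^2/n!\le1/N$. Given that it has none, its entries form a uniformly random $t$-wise uniform set of size $N$. The total error is $O(\delta)\le\delta^{1/2}=N^{-1/C}$.
\end{proof}

\subsection{Designs}

\begin{proof}[Proof of Corollary \ref{cor:design}]
If $g$ is a random entry of a $t$-wise uniform tuple, then $g([k])$ contains any given $t$-set with probability $\binom kt/\binom nt$. These images therefore form a $t$-design, and the first claim follows from Theorem \ref{thm:construct}.

For the second claim, if $n<2t+2$ we output all $k$-subsets. Otherwise take $X'$ and $K$ from Lemma \ref{lem:reservoir}(2). If $\binom nk<K^2\kappa_t^2$, we again output all $k$-subsets. In the remaining case, spreadness shows that two given entries of $X'$ produce the same block with probability at most $\kappa_t^2/\binom nk\le K^{-2}$. The design is then simple with probability at least $1/2$, and we repeat until it is.
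\end{proof}

\end{document}
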